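\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\RSW}{\operatorname{RSW}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\Lip}{\operatorname{Lip}}
\DeclareMathOperator{\osc}{osc}

\title{Crossing Estimates and Quasisymmetric S-Embeddings of the Planar Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the FK-Ising model on an infinite planar graph satisfies the Russo-Seymour-Welsh estimates if and only if it has a proper s-embedding onto the whole plane whose lift to the Minkowski space $\R^{2,1}$ is quasisymmetric. No bounds on degrees, angles or couplings are assumed. Crossing estimates were known to follow from the existence of a uniformly space-like embedding with some local regularity \cite{mahfouf}; we replace this hypothesis by a Lorentz invariant one and establish the converse. For layered models, the criterion becomes the Muckenhoupt condition $A_2$. The proof builds on the idea, taken from \cite{park}, of choosing the Lorentz frame locally.
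\end{abstract}

\maketitle

\section{Introduction}
For the planar Ising model with inhomogeneous couplings, the working definition of (near-)criticality is given by the \emph{Russo-Seymour-Welsh} (RSW) estimates: in the Fortuin-Kasteleyn (FK) representation, primal and dual circuits appear at every place and scale with uniformly positive probability. These were proved on the square lattice in \cite{dhn} and on isoradial graphs in \cite{chelkak-smirnov}, using the fermionic observables of Smirnov \cite{smirnov}. We refer to \cite{grimmett} for the FK model and its monotonicity properties.

To treat general weighted graphs, Chelkak \cite{chelkak} introduced \emph{s-embeddings}, which realise the model as a discrete surface in $\R^{2,1}$. Mahfouf \cite{mahfouf} showed that RSW holds if this surface is uniformly space-like, a condition written $\Lip(\kappa,\delta)$, and satisfies a local regularity assumption called Exp-Fat. Under a stronger bounded geometry assumption, Chelkak and Wei \cite{chelkak-wei} extended the estimates to rough quadrilaterals, and Park \cite{park} obtained convergence to $\operatorname{SLE}_{16/3}$ when the surfaces approximate a maximal one.

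Each of these results starts from a good embedding. Such embeddings have been found for particular families, e.g.\ doubly periodic \cite{chelkak}, layered \cite{chm}, or small perturbations of the square lattice \cite{mahfouf-random}. Which infinite models possess one is a question raised in \cite[Section 1]{mahfouf}, following \cite{chelkak}. In particular, it was not known whether the geometry detects \emph{every} model with crossing estimates.

We show that it does, provided non-degeneracy is expressed in a Lorentz invariant way. RSW implies that a proper s-embedding onto the whole plane exists, and that every such embedding distorts ratios of distances by a bounded amount, distances in the target being those of $\R^{2,1}$. Conversely, this property implies RSW. The closest result we know concerns random walks: in \cite{bclr}, ellipticity of the walk on a \emph{given} Tutte embedding, together with bounds on its invariant measure, is shown to be equivalent to the analogue of $\Lip(\kappa,\delta)$.

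Our starting point is the device by which Park \cite{park} handles curved surfaces. Since isometries of $\R^{2,1}$ do not change the model, one may use a different one near each point, so as to make the surface locally horizontal. Our surfaces need not have tangent planes. Nevertheless, we show that RSW selects, for every ball, a frame in which the ball has bounded shape. The main new tool comes from running the same device in the opposite direction. A large boost presses a thin piece of the surface onto a \emph{light-like} plane, and near such a plane we can construct discrete solutions with a prescribed crease (Proposition \ref{prop:crease}). These solutions drive both implications, and they replace the regularity theory of s-holomorphic functions.

\subsection{The FK-Ising model and its s-embeddings}
Let $G$ be a planar graph with vertices $G^\bullet$ and faces $G^\circ$. Let $\Lambda$ be the bipartite incidence graph on $G^\bullet\cup G^\circ$. Its edges $c=(c^\bullet c^\circ)$ are called \emph{corners}. Its faces $e=(v_0^\bullet v_0^\circ v_1^\bullet v_1^\circ)$, called \emph{quads}, correspond to the edges of $G$. We assume that $\Lambda$ has no multiple edges, as it must if it is to be drawn with straight segments.

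Each quad carries a coupling $J_e\in(0,\infty)$, and a dual coupling defined by $\sinh 2J_e\sinh2J_e^*=1$. The free \emph{FK-Ising measure} on a finite subgraph is
\begin{equation}
\mathbb P[\mathsf P]\propto 2^{\#\operatorname{clusters}(\mathsf P)}\prod_{e\in\mathsf P}(e^{2J_e}-1).
\end{equation}
By a \emph{full-plane model} we mean such a weighted graph, drawn in $\C$ so that the quads have diameter at most $1$ and form a locally finite tiling. The drawing only serves to define distances $|v-v'|$ and discs $B(z,r)$; think of $\frac12\mathbb Z^2$ with arbitrary couplings.

A \emph{solution} is a real spinor $X$ on the corners, branching around each vertex and each quad, which satisfies the propagation equation
\begin{equation}\label{eq:prop}
\cosh (2J_e)\,X(c_{ij})=X(c_{i,1-j})+\sinh(2J_e)\,X(c_{1-i,j}),\qquad c_{ij}=(v_i^\bullet v_j^\circ),
\end{equation}
for adjacent lifts of the three corners; see \cite[Section 1.2]{chelkak}. For two solutions, the rule $H[X,Z](c^\bullet)-H[X,Z](c^\circ)=X(c)Z(c)$ consistently defines a function up to an additive constant. We write $H_X=H[X,X]$. The \emph{s-embedding} given by a pair $(X,Y)$ is the map $(\cS,\cQ)$ into $\C\times\R\cong\R^{2,1}$, where
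\[
w=H_X,\quad y=H[X,Y],\quad u=H_Y,\qquad x=\tfrac12(w-u),\quad \cS=x+iy,\quad \cQ=\tfrac12(w+u).
\]
Along a corner we have $\Delta\cS=\frac12(X+iY)^2$ and $\Delta\cQ=|\Delta\cS|$, so this is the definition of \cite{chelkak}. The embedding is \emph{proper} if $\cS$ extends to a homeomorphism onto its image taking each quad to a straight quadrilateral. It is \emph{entire} if, moreover, this image is $\C$. The Minkowski distance between two vertices is given by
\[
d^2=|\Delta\cS|^2-(\Delta\cQ)^2=(\Delta y)^2-\Delta w\,\Delta u,
\]
which is non-negative for entire embeddings. We compare the following two conditions.
\begin{enumerate}
\item[$\RSW$:] there are $\varrho,r_0>0$ such that, for all $z\in\C$ and $r\ge r_0$, the free measure on $B(z,2r)\setminus B(z,r)$ has an open circuit around $B(z,r)$ with probability at least $\varrho$, and the same holds for the dual model.
\item[$\QS$:] there are $K,r_1>0$ such that $d(v,v')\le K\,d(v,v'')$ for all vertices with $|v-v''|\ge r_1$ and $|v-v'|\le2|v-v''|$.
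\end{enumerate}
The second is a large-scale form of quasisymmetry \cite{tv}. Note that $d$ need not satisfy the triangle inequality.

\begin{thm}\label{thm:main}
For a full-plane model, the following are equivalent.
\begin{enumerate}
\item[(i)] $\RSW$ holds.
\item[(ii)] There is an entire s-embedding satisfying $\QS$.
\item[(iii)] Entire s-embeddings exist, and all of them satisfy $\QS$.
\end{enumerate}
The constants in either condition may be chosen depending only on those in the other.
\end{thm}

\subsection{Acausal surfaces and applications}
The passage from geometry to crossings rests on a local statement which needs no quantitative assumption.

\begin{thm}\label{thm:acausal}
Let $(\cS_n,\cQ_n)$ be proper s-embeddings, of arbitrary weighted graphs, covering a domain $D\subset\C$ by quads whose maximal diameter tends to $0$. Suppose that $\cQ_n\to\vartheta$ locally uniformly in $D$, and that the graph of $\vartheta$ contains no light-like segment. Then, for every topological annulus $A\Subset D$, the probability of an open circuit around $A$ under the free measure on $A$ has positive lower limit. The same holds for the dual models.
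\end{thm}
\begin{proof}
See Section \ref{subsec:crossings}.
\end{proof}

Recall that $\Lip(\kappa,\delta)$, for $\kappa<1$, means that $|\Delta\cQ|\le\kappa|\Delta\cS|$ for all pairs of vertices with $|\Delta\cS|\ge\delta$. It forces the quads to have diameter at most $2\delta$, and all limits as $\delta\to0$ to be $\kappa$-Lipschitz. By compactness we obtain the following, which settles a point left open in \cite[Section 1.2]{chelkak-wei}: Exp-Fat is not needed for crossing estimates.

\begin{corollary}
For each $\kappa<1$ there are $C,\varrho>0$ with the following property. If a proper s-embedding satisfies $\Lip(\kappa,\delta)$ and covers $B(z,3r)$ with $r\ge C\delta$, then the two circuit probabilities in $\RSW$, for the annulus $B(z,2r)\setminus B(z,r)$ of the $\cS$-plane, are at least $\varrho$.
\end{corollary}

Theorem \ref{thm:main} decides whether RSW holds as soon as one entire embedding is known. For example, it gives a complete answer for layered models.

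\begin{corollary}\label{cor:layered}
On the square lattice, put the coupling $J_n$ on the horizontal edges between columns $n$ and $n+1$, and $I_n$ on the vertical edges of column $n$, all in a compact subset of $(0,\infty)$. Define $\omega_0=1$ and $\omega_{n+1}/\omega_n=e^{4I_{n+1}}\tanh^2J_n$. Then $\RSW$ holds if and only if
\begin{equation}\label{eq:A2}
\sup_{m<n}\ \frac1{(n-m)^2}\sum_{m\le i<n}\omega_i\sum_{m\le i<n}\omega_i^{-1}<\infty .
\end{equation}
\end{corollary}

\begin{remark}
The weights $\omega_n=(1+|n|)^a$ describe couplings which deviate from criticality like $a/n$, as in the extended defects of \cite{hvl}. Here $\RSW$ holds exactly for $|a|<1$. For $a\neq0$, the embedding used in the proof becomes light-like at infinity, so it violates $\Lip(\kappa,\delta)$ in every Lorentz frame. We do not prove that entire embeddings are unique up to similarity, and we make no claim about other embeddings of these models.
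\end{remark}

\subsection{Outline of the paper}
Sections \ref{subsec:geometry} and \ref{subsec:observables} collect the discrete tools and state Proposition \ref{prop:crease}. Section \ref{subsec:crossings} deduces Theorem \ref{thm:acausal} and (ii)$\Rightarrow$(i), and the proposition is proved in Section \ref{subsec:crease}. Section \ref{subsec:tame} reduces (i)$\Rightarrow$(iii) and Corollary \ref{cor:layered} to a distortion estimate, Proposition \ref{prop:distortion}, which is proved in Section \ref{subsec:distortion}. The implication (iii)$\Rightarrow$(ii) is trivial. The constant $C$ may change from line to line.

\section{From the Embedding to Crossing Estimates}

\subsection{Lorentz geometry and sign changes}\label{subsec:geometry}
An \emph{angle} $(v,e)$ consists of a quad $e$ and one of its vertices. Write $c,c'$ for the corners of $e$ at $v$, and $\hat v$ for the opposite vertex. For primal $v$, equation \eqref{eq:prop} gives
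\begin{equation}\label{eq:diag}
H_X(\hat v)-H_X(v)=\frac{X(c)^2+X(c')^2-2\cosh(2J_e)X(c)X(c')}{\sinh^2 2J_e}.
\end{equation}
For dual $v$, the same formula holds with $J_e^*$ in place of $J_e$ and with the left side negated.

Assign arbitrary signs to the zero values of $X$. We say that $X$ \emph{changes sign} at $(v,e)$ if $X(c)$ and $X(c')$ have opposite signs. As $X$ is a spinor, it has an odd number of sign changes around each quad and around each interior vertex.

Suppose that $X\not\equiv0$ on $e$. Then $X$ vanishes on at most one corner of $e$, because two adjacent values determine the others and $X(c_{00})^2+X(c_{11})^2=X(c_{01})^2+X(c_{10})^2$. By \eqref{eq:diag}, $X$ cannot change sign at two opposite angles of $e$, so it does so at exactly one angle. We draw the diagonal of $e$ issuing from that angle. Along it, $H_X$ strictly increases if it is primal and strictly decreases if it is dual. Adding arbitrary diagonals in the quads where $X\equiv0$, we obtain a triangulation $\cT_X$. We call $X$ \emph{regular} if there are no such quads.

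\begin{lemma}\label{lem:ascend}
Let $X\not\equiv0$ satisfy \eqref{eq:prop} on an edge-connected set of quads. Unless $v$ is a primal vertex with no sign change, there is a path in $\cT_X$ from $v$ along which $H_X$ is non-decreasing and not constant. The same holds with `dual' and `non-increasing'.
\end{lemma}
\begin{proof}
Suppose $v$ lies on a quad where $X\equiv0$. Move through such quads to a corner they share with a quad where $X\not\equiv0$. Of the other two vertices of the latter, one is strictly higher and one strictly lower. If $v$ lies on no such quad, follow a non-zero corner when $v$ is dual, and the diagonal at a sign change when $v$ is primal.
\end{proof}

A \emph{frame} is a basis of the span of $X$ and $Y$. A change of frame $g$ acts on $\R^{2,1}$ as a similarity, multiplying $d$ by $|\det g|$. The frame $(\lambda X,Y/\lambda)$ gives the boost $(\lambda^2w,y,\lambda^{-2}u)$, and rotations are described by
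\begin{equation}\label{eq:rotate}
H_{X\cos\phi+Y\sin\phi}=\cQ+x\cos2\phi+y\sin2\phi .
\end{equation}

The sides of an embedded quad are light-like, and its diagonals are space-like by \eqref{eq:diag}. Since $d^2$ is affine in each variable along light-like segments, $\cQ$ is $1$-Lipschitz on the boundary of the quad. We extend it inside as a $1$-Lipschitz function. A proper embedding thus becomes a surface, the graph of a function $\cQ$ which is $1$-Lipschitz on convex sets. We call a piece of it \emph{achronal} if $d^2\ge0$ for all pairs of its points. An achronal piece is proper in every frame.

The next lemma describes the \emph{S-graphs} of \cite{chelkak}.

\begin{lemma}\label{lem:darts}
Consider an achronal proper embedding in which $X$ has no zero values. Then $\pi=(w,y)$ maps the quads onto non-overlapping non-convex quadrilaterals, with reflex angles where $X$ changes sign. Hence $\pi$ draws $\cT_X$ as a straight-line triangulation.
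\end{lemma}
\begin{proof}
Let $X$ change sign at $(v,e)$. Polarising \eqref{eq:diag} shows that $H[X,Z](v)$ is an average of the values at the other three vertices of $e$, with positive weights independent of $Z$. As $X$ and $Y$ are linearly independent on $e$, the point $\pi(v)$ lies inside a non-degenerate triangle formed by the other three. Finally, $(x+s\cQ,y)$ is injective on the surface for $0\le s<1$, and tends to $\pi$ as $s\uparrow1$.
\end{proof}

\subsection{Analysis of the integrated observables}\label{subsec:observables}
Put
\[
\Phi_J(a,b)=\frac{a+b+2\cosh(2J)\sqrt{ab}}{\sinh^22J},
\]
which increases strictly in $a,b\ge0$ and decreases in $J$. Let $H$ be a function with $H(c^\bullet)\ge H(c^\circ)$ on all corners. At an angle $(v,e)$, let $a,b$ be its absolute increments along $c,c'$, and consider the inequalities
\begin{equation}\label{eq:super}
H(\hat v)\le H(v)+\Phi_{J_e}(a,b)\quad(v\text{ primal}),\qquad H(\hat v)\le H(v)-\Phi_{J_e^*}(a,b)\quad(v\text{ dual}).
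\end{equation}
We call $H$ a \emph{supersolution} at a primal vertex if \eqref{eq:super} holds at all of its angles, and at a dual vertex if it holds at one of them at least. By \eqref{eq:diag}, $H_X$ is a supersolution whenever $X$ solves \eqref{eq:prop} for couplings $J'\ge J$. The following is a one-sided variant of the comparison principle \cite[Proposition 2.11]{chelkak}, an observation due to Park.

\begin{lemma}\label{lem:touch}
Let $H$ satisfy \eqref{eq:super} at $(v,e)$, and let $X\not\equiv0$ on $e$. If $v$ is primal, assume that $X$ changes sign at $(v,e)$. If the maximum of $H_X-H$ over the vertices of $e$ is attained at $v$, then it is also attained at a vertex where $H_X$ is strictly larger.
\end{lemma}
\begin{proof}
Let $a_X,b_X$ be the absolute increments of $H_X$; they are not both zero. If $v$ is primal, maximality gives $a_X\ge a$ and $b_X\ge b$. Thus $H_X(\hat v)-H_X(v)=\Phi_{J_e}(a_X,b_X)\ge H(\hat v)-H(v)$, and $\hat v$ is as required. If $v$ is dual, then $a_X\le a$, $b_X\le b$, and
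\[
H(\hat v)-H(v)\le-\Phi_{J^*_e}(a,b)\le-\Phi_{J^*_e}(a_X,b_X)\le H_X(\hat v)-H_X(v).
\]
Maximality forces equality throughout. So $a_X=a$, $b_X=b$, and one of the primal vertices of $e$ is as required.
\end{proof}

Consequently, if $X$ is regular and $H$ is a supersolution, the maximisers of $H_X-H$ over a finite region cannot all be interior: consider one with largest $H_X$.

Given a simple cycle of $\Lambda$, keep its inside and join its primal vertices to one new dual vertex, with coupling $1$ on the new quads. We call the resulting simple quadrangulation of the sphere a \emph{closure}.

\begin{lemma}\label{lem:barrier}
On a closure, fix a corner $c_0$ and couplings $J'\in[0,\infty]$, with FK measure $\mathbb P'$. There is a function $H$ with values in $[0,1]$, with $H(c_0^\bullet)=1$, $H(c_0^\circ)=0$ and $H(c^\bullet)\ge H(c^\circ)$ for all $c$, such that:
\begin{enumerate}
\item[(a)] $H$ is constant along primal edges with $J'=\infty$ and dual edges with $J'=0$. A dual vertex other than $c_0^\circ$, all of whose quads have $J'=\infty$, has the same value as its neighbours.
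\item[(b)] The inequality \eqref{eq:super}, for the original couplings, holds at every primal angle of a quad with $J'\ge J$. It holds at some angle of every dual vertex other than $c_0^\circ$ all of whose quads have $J'\ge J$.
\item[(c)] If $c^\circ$ is joined to $c_0^\circ$ by dual edges with $J'=0$, then $H(c^\bullet)=\mathbb P'[c^\bullet\leftrightarrow c_0^\bullet]^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace the couplings $0$ and $\infty$ by $1/k$ and $k$. The Kadanoff-Ceva correlation $X(c)=\mathbb E[\sigma_{c^\bullet}\mu_{c^\circ}\sigma_{c_0^\bullet}\mu_{c_0^\circ}]$ satisfies \eqref{eq:prop}, branches everywhere except around $c_0^\bullet$ and $c_0^\circ$, and has $X(c_0)^2=1$; see \cite{kc} and \cite[Section 1.2]{chelkak}. Normalise $H_X(c_0^\circ)=0$. Lemma \ref{lem:ascend} gives $0\le H_X\le1$. Let $H$ be a subsequential limit as $k\to\infty$.

Then (a) and (b) follow from \eqref{eq:diag}. For the second part of (a), use that $\Phi_{k^*}(a,b)\le1$ at a sign change, while $k^*\to0$. For (c), run the disorder line through the vanishing couplings, so that $|X(c)|$ tends to the correlation of $\sigma_{c^\bullet}$ and $\sigma_{c_0^\bullet}$.
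\end{proof}

We can now state our main tool. The plane $\cQ=x$ is light-like, and on it $w=2x$ and $u=0$.

\begin{proposition}\label{prop:crease}
For all $t\in\R$ and $\tau>0$ there is $\eta>0$ with the following property. Suppose that a proper s-embedding covers the rectangle $\{|2x|,|y|\le\frac32\}$ by quads of diameter at most $\eta$, and that $|\cQ-x|\le\eta$ there. Then there is a regular solution $\tilde X$ on the quads inside $\{|2x|+|y|\le\frac12\}$ such that $\big|H_{\tilde X}-2x-t|y|\big|\le\tau$ at their vertices.
\end{proposition}

\subsection{Crossing estimates}\label{subsec:crossings}
We first prove a strong minimum principle. We use Hopf's exponential barrier and relaxed limits as in \cite{bs}. Proposition \ref{prop:crease} stands in for the consistency of the discrete scheme.

\begin{lemma}\label{lem:hopf}
In the setting of Theorem \ref{thm:acausal}, let $H_n$, with values in $[0,1]$, be supersolutions at all vertices in a domain $O\subset D$. Let $h(q)=\liminf_{n\to\infty,\,v\to q}H_n(v)$. Then either $h\equiv0$ or $h>0$ everywhere in $O$.
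\end{lemma}
\begin{proof}
The set $\{h>0\}$ is open. Suppose it has a boundary point $q_0\in O$, and take a closed disc $B\subset O$ centred at $q_0$. By assumption, $|\vartheta(q)-\vartheta(q')|<|q-q'|$ for distinct points of $B$. Hence we may choose $p$ near $q_0$, with $h(p)>0$, so that the function $W(q)=\vartheta(q)-|q-p|$ satisfies $W(q_0)>W_1>\max_{\partial B}W$ for some $W_1$. Fix $s,m>0$ with $h\ge m$ on $B(p,s)$. The set $E=\{q\in B:W(q)\ge W_1,\ |q-p|\ge s\}$ is a compact subset of the interior of $B$.

For $\varepsilon>0$, let $\psi=\mu(e^{W/\varepsilon}-e^{W_1/\varepsilon})$, with $\mu>0$ so small that $\psi<m$ on $B$. Let $v_n$ maximise $\psi-H_n$ over the vertices in $B$. Since $\psi(q_0)>0=h(q_0)$, along a subsequence we have $v_n\to q_*\in E$.

Move $(q_*,\vartheta(q_*))$ to the origin and rotate so that $p$ lies on the positive $x$-axis. On a disc $B_*\subset B$ about $q_*$, whose radius is independent of $\varepsilon$, we have $W-W(q_*)\ge\vartheta+x-y^2/s$. Now pass to the frame $(X/\sqrt\varepsilon,Y/\sqrt\tau)$, with coordinates
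\[
\hat w=w/\varepsilon,\qquad\hat y=y/\sqrt{\tau\varepsilon},\qquad\hat u=u/\tau .
\]
With $\lambda=\mu e^{W(q_*)/\varepsilon}$, the choice of $v_n$ gives
\begin{equation}\label{eq:below}
\hat H_n:=\lambda^{-1}(H_n-H_n(v_n))\ge e^{\hat w-\tau\hat y^2/s}-1-o(1)\quad\text{on }B_*.
\end{equation}

On the limit surface over $B_*$, the equations $w=y=0$ hold only at $q_*$. By compactness, the piece $\{|\hat w|,|\hat y|\le2\}$ therefore shrinks to $q_*$ as $\varepsilon\to0$, uniformly over $q_*\in E$. So $\hat u\to0$ on this piece. Since $w$ is monotone on horizontal lines, $(\hat w,\hat y)$ maps the piece onto $[-2,2]^2$. Thus, for fixed $\tau$, small $\varepsilon$ and then large $n$, Proposition \ref{prop:crease} applies in the new frame with $t=-1$. Together with \eqref{eq:below} it yields
\[
H_{\tilde X}-\hat H_n\le-(e^{\hat w}-1-\hat w+|\hat y|)+C\tau,\qquad (H_{\tilde X}-\hat H_n)(v_n)\ge-C\tau,
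\]
where $C$ depends only on $s$. The expression in brackets is positive away from the origin. For small $\tau$, all maximisers of $H_{\tilde X}-\hat H_n$ thus lie in $\{|\hat w|+|\hat y|<\frac14\}$. As $\hat H_n$ is a supersolution, this contradicts Lemma \ref{lem:touch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acausal}]
Let $\Pi\Subset D$ be a rectangle and let $\Pi_\pm$ be disjoint blocks cut off at its two ends. We discretise each of them by the main component of the primal edges it contains. On a closure containing $\Pi$, set $J'=\infty$ in $\Pi_\pm$, $J'=J$ in the rest of $\Pi$, and $J'=0$ elsewhere. Apply Lemma \ref{lem:barrier} with $c_0$ joining $\Pi_-$ to the outer face of $\Pi$.

The resulting functions are supersolutions inside $\Pi$. They equal $1$ inside $\Pi_-$ and $\mathbb P'[\Pi_-\leftrightarrow\Pi_+]^2$ inside $\Pi_+$. Lemma \ref{lem:hopf} gives
\begin{equation}\label{eq:mixed}
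\liminf_{n\to\infty}\mathbb P'[\Pi_-\leftrightarrow\Pi_+]>0 .
\end{equation}
The dual estimate also holds, since duality only replaces $\cQ$ by $-\cQ$.

It remains to remove the wiring; compare \cite[Proposition 2.10]{dgp}. Cut $\Pi$ into five blocks, the outer ones being $\Pi_\pm$. Let $\mathcal A$ be the event that the middle block is crossed in the direction of $\Pi$, so that $\mathbb P'[\mathcal A]\ge C^{-1}$. Given the configuration elsewhere, each of the second and fourth blocks is cut by a dual path with probability at least $C^{-1}$. This follows by monotonicity from the dual of \eqref{eq:mixed}, for a transversal rectangle with end blocks outside $\Pi$.

Hence, with probability at least $C^{-3}$, the event $\mathcal A$ occurs while the clusters of $\Pi_\pm$ avoid the middle block. Given these clusters, the rest of $\Pi$ has free boundary conditions. So $\mathcal A$ has probability at least $C^{-3}$ under the free measure on $\Pi$. Finitely many such crossings form a circuit in $A$, and the FKG inequality concludes.
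\end{proof}

\begin{proof}[Proof of {\rm(ii)$\Rightarrow$(i)} in Theorem \ref{thm:main}]
Suppose not. Then there are embeddings satisfying $\QS$ with the same constants, and annuli of radii $r_n\to\infty$ whose primal or dual circuit probabilities tend to $0$. Rescale the drawings so that these annuli become $B(0,2)\setminus B(0,1)$.

Iterating $\QS$ shows that, for large $n$,
\begin{equation}\label{eq:chain}
d(p,p')\le C(\lambda)\,d(q,q')\quad\text{if $|q-q'|\ge s$ and the four points lie in a disc of radius $\lambda s$}.
\end{equation}
Here $s>0$ is fixed. The bound extends from vertices to points on the edges of $\Lambda$, as $d^2$ is affine along them. We normalise $d$ to be of order $1$ at distance $1$ in $B=B(0,5)$.

\emph{There are frames in which the images of $B$ are bounded.} Put one vertex of $B$ at the origin of $\R^{2,1}$. By polarisation, the products $yy'-\frac12(wu'+uw')$ of the images of vertices in $B$ are bounded. Let $(w,y,u)$ be the image with largest Euclidean norm $M$, and suppose $M$ is large. After a rotation, $y=0$ and $|w|\asymp M$, so that $u=O(1/M)$. Any other image then has $u'=O(1/M)$, and hence $y'=O(1)$. The boost $(w/M,y,Mu)$ makes all of them bounded.

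\emph{In these frames the embeddings are asymptotically equicontinuous.} Let $p_n,p_n'$ be vertices of $B(0,4)$ with $|p_n-p_n'|\to0$, and let the difference of their images converge. After a rotation, the limit is $(w_*,0,u_*)$. Follow the ray $\cS(p_n)+\R_+$, along which $y$ is constant, $w$ is non-decreasing and $u$ is non-increasing. For $j\ge1$, take its first point on an edge at distance at least $4^{-j}$ from $p_n$ in the drawing. Along a subsequence, the increments from $p_n$ to these points converge to $(w_j,0,u_j)$. By \eqref{eq:chain},
\[
(w_j-w_{j+1})(|u_j|-|u_{j+1}|)\ge C^{-1}w_j|u_j|>0,
\]
so $w_j$ and $u_j$ both decay geometrically. Next, $|w_*u_*|\le Cw_j|u_j|$ for all $j$, so one factor vanishes, say $w_*=0$. Comparing the distances from $p_n'$ and $p_n$ to the $j$-th point now gives $w_j|u_j-u_*|\le Cw_j|u_j|$. Hence $u_*=0$ as well.

Along a subsequence, the embeddings thus converge on $B(0,4)$ to a continuous map. By \eqref{eq:chain}, it has $d>0$ for all pairs of distinct points. Its planar component is therefore a homeomorphism onto a domain, and the limit surface has no light-like segment. Theorem \ref{thm:acausal}, applied to the image of a slightly smaller annulus, gives a contradiction.
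\end{proof}

\subsection{Proof of Proposition \ref{prop:crease}}\label{subsec:crease}
It suffices to treat a sequence of embeddings with $\eta\to0$, and we may pass to subsequences. After a negligible rotation, $X$ has no zero values. Since $\pi=(2x,y)+o(1)$, the triangulation of Lemma \ref{lem:darts} covers the square $\mathsf R=\{|w|+|y|\le1\}$. After a negligible translation, it is in general position with respect to $\partial\mathsf R$.

We use the following theorem of Floater \cite{floater}, a discrete form of the Rad\'o-Kneser-Choquet theorem. Consider a piecewise linear map of a triangulated polygon which sends each interior vertex to an average, with positive weights, of the images of its neighbours. Suppose it maps the boundary homeomorphically onto the boundary of a convex polygon, and sends no interior edge joining two boundary vertices into that boundary. Then it is injective.

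\subsubsection*{Step 1} There is a solution $Z$, on the quads mapped inside $\mathsf R$, of the form $Z=\alpha X+\beta Y$ on each quad with $|\alpha|+|\beta|\le1$. Moreover $H[X,Z]=A\circ\pi$, where $A$ is $1$-Lipschitz on $\mathsf R$ and equals $|y|$ on $\partial\mathsf R$.
\begin{proof}
Cut the triangles along $\partial\mathsf R$, and triangulate the resulting convex pieces without further vertices. Each interior vertex $v$ has exactly one reflex angle. It is an average, with positive weights, of the far ends of three possibly truncated edges: the two sides of this angle and its diagonal.

These weights define a martingale with non-zero steps, which must reach $\partial\mathsf R$. So there is a unique piecewise linear function $A$ with the same mean value property and boundary values $|y|$. It is affine on each quadrilateral inside $\mathsf R$, with some gradient $(\alpha,\beta)$. Put $Z=\alpha X+\beta Y$ there. Adjacent quads give the same value on their common corner $c$, since $X(c)Z(c)$ is the increment of $A$ along $c$.

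For $\xi\in(-1,1)^2$, the map $p\mapsto p+A(p)\xi$ has the same mean value property. It sends the sides of $\mathsf R$ linearly onto those of a strictly convex quadrilateral, preserving orientation. If we perturb the weights to make them positive on all neighbours, Floater's theorem gives an injective map with these boundary values. Removing the perturbation, we find that the Jacobian $1+\nabla A\cdot\xi$ is non-negative. Hence $|\partial_wA|+|\partial_yA|\le1$.
\end{proof}

\subsubsection*{Step 2} Inside $\{|2x|+|y|<1\}$ we have $H[X,Z]\to|y|$, and $H[Y,Z]$ tends to a constant.
\begin{proof}
We work in the $\cS$-plane. As $|\nabla\cQ|\le1$, the function $u=\cQ-x$ satisfies $|\nabla u|^2\le2(1-\partial_x\cQ)=-2\partial_xu$. Integrating, we get $\nabla u\to0$ in $L^2$. Extend $f=H[X,Z]$, $g=H[Y,Z]$ and $H_Z$ continuously into the quads by
\begin{equation}\label{eq:forms}
df=\alpha\,dw+\beta\,dy,\qquad dg=\alpha\,dy+\beta\,du,\qquad dH_Z=\alpha^2dw+2\alpha\beta\,dy+\beta^2du .
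\end{equation}
These functions are uniformly Lipschitz, so we may assume that they converge locally uniformly. Since $dw=2dx+du$, we have $\nabla f=(2\alpha,\beta)+o(1)$ and $\nabla g=(0,\alpha)+o(1)$ in $L^2_{\rm loc}$. The limits therefore satisfy $\partial_xg=0$ and $\partial_xf=2\partial_yg$. So $f$ is affine on each horizontal chord. It equals $|y|$ at both ends, whence $f=|y|$ and $g$ is constant.
\end{proof}

\subsubsection*{Step 3} $H_Z$ tends to a constant.
\begin{proof}
Normalise $g\to0$. For a smooth compactly supported $\varphi$, integration by parts gives $\int\varphi\,df\wedge dg=\int g\,d\varphi\wedge df\to0$. But $df\wedge dg=(2\alpha^2+o(1))\,dx\wedge dy$, so $\alpha\to0$ in $L^2_{\rm loc}$. By \eqref{eq:forms}, $\nabla H_Z\to0$ in $L^2_{\rm loc}$.
\end{proof}

Finally, $\tilde X=X+\frac t2Z$ has $H_{\tilde X}=w+tf+\frac{t^2}4H_Z\to2x+t|y|$, up to a constant. It is regular after an arbitrarily small change of $t$. \qed

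\section{From Crossing Estimates to the Embedding}

\subsection{Finite embeddings and their limits}\label{subsec:tame}
We consider s-embeddings of $\Lambda$, and of closures from which one new quad, the \emph{outer face}, has been removed. In the second case, $\cT_Z$ includes a diagonal of the outer face, which we may choose. We call $Z$ \emph{monotone} if, for every $t$, each of the sets $\{H_Z>t\}$ and $\{H_Z<t\}$ induces a connected or empty subgraph of $\cT_Z$. An embedding is \emph{tame} if it is proper and achronal, and monotone solutions are dense in the span of $X$ and $Y$.

\begin{lemma}\label{lem:entire}
Entire embeddings are tame.
\end{lemma}
\begin{proof}
The function $\cQ$ is $1$-Lipschitz on $\C$, so the surface is achronal. After a generic rotation, $X$ has no zero values, and it suffices to show that such an $X$ is monotone. For $p,q$ in the $\cS$-plane, the bound $\cQ(q)\le\cQ(p+s)+|q-p-s|$ gives $w(q)\le w(p+s)+o(1)$ as $s\to+\infty$. Arguing likewise at $-\infty$, we see that $w$ runs from $\inf w$ to $\sup w$ on every horizontal line. So the triangulation of Lemma \ref{lem:darts} fills a strip $(\inf w,\sup w)\times\R$. The parts $\{w>t\}$ and $\{w<t\}$ of this strip are connected, and hence so are the induced subgraphs.
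\end{proof}

Embeddings of finite dimer graphs with an outer face of degree four were constructed in \cite{klrr}. We give a direct argument for the Ising model, which also controls limits.

\begin{lemma}\label{lem:finite}
On a closure with its outer face removed, the solutions form a two-dimensional space, which gives a tame embedding. Any non-zero pointwise limit of such solutions, along closures exhausting $\Lambda$, is regular.
\end{lemma}
\begin{proof}
Let there be $V$ vertices. Then there are $2V-4$ corners, $V-3$ inner quads and $V-4$ inner vertices. Each quad imposes two equations, so the space has dimension at least $2$. Let $Z\neq0$ be a solution.

\emph{$Z$ is monotone.} By parity, $Z$ changes sign at some boundary vertex, say a primal one. By Lemma \ref{lem:ascend}, every vertex is joined by a non-decreasing path to the other primal boundary vertex, and by a non-increasing path to one of the two dual boundary vertices. It suffices to join the latter two across the outer face.

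\emph{$Z$ is regular.} First, $Z$ vanishes on at most one boundary corner. Otherwise three boundary vertices would share a value, so that a dual vertex would maximise $H_Z$ or a primal one would minimise it, against Lemma \ref{lem:ascend}.

Now let $\mathsf C$ be an edge-connected component of quads on which $Z\equiv0$, with $H_Z=t$ there. Its boundary is a non-empty even subgraph of a simple bipartite graph, so it has at least four corners. Hence three distinct inner quads with $Z\not\equiv0$ share a corner with $\mathsf C$. Each of them has one vertex above the level $t$ and one below. Join a point inside each of the three quads to $\mathsf C$, to $\{H_Z>t\}$ and to $\{H_Z<t\}$. This gives a planar graph with a $K_{3,3}$ minor, which is impossible. The same argument applies to a limit $Z$, using the sets $\{H>t+\varepsilon\}$ and $\{H<t-\varepsilon\}$ of a close approximant.

\emph{The embedding is proper and achronal.} By regularity, restriction to any quad is injective, so the dimension is $2$. Let $X,Y$ be a basis. Each non-zero solution has exactly one sign change in each inner quad. By counting, it has exactly one at each inner vertex, and one in total at the boundary.

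Across each angle, $X+iY$ turns by an amount in $(-\pi,\pi)\setminus\{0\}$. Average the number of sign changes of $X\cos\phi+Y\sin\phi$ over $\phi$. We find that the absolute turns add up to $\pi$ around each inner quad, around each inner vertex, and along the boundary. The signed sums are odd multiples of $\pi$, so all turns have the same direction. Thus the quads are mapped to equally oriented simple quadrilaterals, and $\cS$ is a local homeomorphism in the interior.

The four boundary values of $(X,Y)$ are pairwise linearly independent. Choose the frame so that two opposite ones are orthonormal. Since $w,y,u$ are single-valued, so are the other two. The boundary is then mapped onto a rhombus, and $\cS$ is a homeomorphism onto the convex region it bounds. Achronality follows.
\end{proof}

The following proposition says that each ball has a frame of its own in which it looks flat, up to bounded distortion. Oscillations of discrete functions are taken over vertices.

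\begin{proposition}\label{prop:distortion}
Assume $\RSW$. There are $C,\gamma>0$, depending only on its constants, with the following properties. Let $r\ge C$, and consider a tame embedding of a graph which agrees with $\Lambda$ on $B(v,Cr)$. For $Z$ in the span of $X$ and $Y$, write $N_r(Z)=\osc_{B(v,r)}H_Z$. Then
\begin{equation}\label{eq:growth}
N_{2r}\le CN_r,\qquad N_s\le C(s/r)^\gamma N_r\quad\text{for }C\le s\le r .
\end{equation}
Moreover, there is a frame, which we call \emph{adapted} to $B(v,r)$, in which
\begin{gather}
C^{-1}\le N_r(X\cos\phi+Y\sin\phi)\le C\quad\text{for all }\phi,\label{eq:adapted}\\
d(v,v')\le C\ \text{ if }|v-v'|\le2r,\qquad d(v,v'')\ge C^{-1}\ \text{ if }|v-v''|=r.\label{eq:separate}
\end{gather}
\end{proposition}

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(iii)} in Theorem \ref{thm:main}]
Ratios of Minkowski distances do not depend on the frame. So every entire embedding satisfies $\QS$, by Lemma \ref{lem:entire} and \eqref{eq:separate}.

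For existence, take the embeddings of Lemma \ref{lem:finite} along an exhaustion of $\Lambda$, in frames adapted to a fixed large disc centred at a vertex $v$. By \eqref{eq:growth}, a subsequence of the pairs $(X,Y)$ converges pointwise. By \eqref{eq:adapted}, no non-trivial combination of the limits is zero, so all of them are regular. Hence no quad degenerates, and the limit $\cS$ is a local homeomorphism with non-overlapping quads.

By \eqref{eq:growth}, the change to a frame adapted to $B(v,r)$ has entries $O(r^{-\gamma/2})$. So \eqref{eq:separate} gives $d(v,v'')\ge C^{-1}|v-v''|^\gamma$ for distant vertices $v''$, and hence for distant points on edges. Since $|\Delta\cS|\ge d$, each bounded set meets finitely many embedded quads. The image of $\cS$ is thus open and closed, and the embedding is entire.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:layered}]
We use an explicit embedding, similar to the one in \cite{chm} for zig-zag layers. On the corners to the left and to the right of the dual column $n+\frac12$, put $Y^2=\omega_n$ and $Y^2=\omega_n\tanh^2J_n$ respectively, and put $X^2=Y^{-2}$. Let $X$ change sign at the right-hand angle of each primal vertex and the left-hand angle of each dual vertex, and let $Y$ do the opposite. Substitution shows that both satisfy \eqref{eq:prop}.

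Up to sign, $y$ is twice the row index, while $w$ and $u$ depend only on the column. From column $n$ to column $n+1$, formula \eqref{eq:diag} gives
\[
\Delta w=\frac1{\omega_n\sinh^2J_n},\qquad\Delta u=-\frac{\omega_n}{\cosh^2J_n}.
\]
The increments between dual columns have the same signs and orders of magnitude. The quads are therefore kites, and they tile the plane since $\Delta x\ge C^{-1}$.

For vertices of the same type in columns $m<n$, we get $d^2-(\Delta y)^2\asymp\sum\omega_i\sum\omega_i^{-1}$, with sums as in \eqref{eq:A2}. For vertices of different types this remains true when $n-m$ is large: in each sum, switch type where the term is smallest. When $n-m$ is bounded, $d^2=(\Delta y)^2+O(1)$.

If $\QS$ holds, comparing horizontal with vertical pairs gives \eqref{eq:A2}. Conversely, \eqref{eq:A2} and the Cauchy-Schwarz inequality give $d(v,v')\asymp|v-v'|$ at large distances, and hence $\QS$. Theorem \ref{thm:main} concludes.
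\end{proof}

\subsection{Proof of Proposition \ref{prop:distortion}}\label{subsec:distortion}
Steps 1--4 concern a single function $H_Z$. By duality, each of their statements also holds for its negative. Steps 5--7 use the linear structure of the space of solutions. We may assume $r_0\ge10$.

\subsubsection*{Step 1} Let $Z$ be any regular solution on $B(z,r')$, let $H=H_Z$, and let $r_0\le r\le r'$. Let $p,q$ be vertices of $B(z,r)$ with $H(q)\le t<H(p)$. Let $U$ be the component of $p$ in the subgraph of $\cT_Z$ induced by $\{H>t\}\cap B(z,r')$. Then
\begin{equation}\label{eq:beurling}
H(p)-t\le C(r/r')^\gamma\max_U(H-t).
\end{equation}
Moreover, if $r'\ge8r$, then
\begin{equation}\label{eq:harnack}
\osc_{B(z,r)}H\le C\Big(\max_{B(z,8r)}H-\max_{B(z,r)}H\Big).
\end{equation}
\begin{proof}
Let $r'=8r$ and $M=\max_U(H-t)$. We show that $H(p)-t\le(1-\varrho)M$. Iterating this gives \eqref{eq:beurling}, and choosing $p,q$ extremal gives \eqref{eq:harnack}.

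Moving to neighbours, we may assume that $p$ is primal and $q$ is dual. Let $\Gamma$ be a simple primal cycle around $z$ in $B(z,7r)\setminus B(z,5r)$. From $q$, follow the dual diagonals at sign changes until a vertex adjacent to $\Gamma$ is reached, and let $c_0$ be a corner joining that vertex to $\Gamma$. On this dual path $\mathsf K$ we have $H\le t$. Next, take a primal path in $B(z,2r)$ from $p$, stopped at its first vertex adjacent to $\mathsf K$.

On a large closure, set $J'=0$ on the quads traversed by $\mathsf K$. Set $J'=\infty$ on the primal path, on $\Gamma$ and outside $\Gamma$, and keep $J'=J$ elsewhere. Let $H'$ be given by Lemma \ref{lem:barrier}. Then $H'=1$ on and outside $\Gamma$. Also $H'(p)=\mathbb P'[p\leftrightarrow\Gamma]^2\le1-\varrho$, by the dual circuit estimate in $B(z,4r)\setminus B(z,2r)$, where $J'\le J$.

It remains to see that $H-t\le MH'$ on $U$. If not, let $v$ be a maximiser of $H-t-MH'$ on $U$ with largest $H$. It lies strictly inside $\Gamma$, and off $\mathsf K$. If $v$ is primal, take an angle $(v,e)$ at which $Z$ changes sign. The diagonal of $e$ in $\cT_Z$ is then primal, so $\mathsf K$ does not traverse $e$. If $v$ is dual, $\mathsf K$ traverses none of its quads, and we take the angle given by Lemma \ref{lem:barrier}(b). In both cases $H'$ satisfies \eqref{eq:super} at $(v,e)$, and each vertex of $e$ either belongs to $U$ or has $H\le t$. Lemma \ref{lem:touch} now contradicts the choice of $v$.
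\end{proof}

This proves the second bound in \eqref{eq:growth}. The other bounds are proved by contradiction. A \emph{scaling sequence} consists of models with the same $\RSW$ constants, tame embeddings, and discs $B(z_n,r_n)$ with $r_n\to\infty$. We rescale the drawings so that these discs become $B(0,1)$, and we require that the regions where the embedded graphs agree with $\Lambda$ then exhaust $\C$. Curves are tacitly approximated by paths in $\Lambda$.

\subsubsection*{Step 2} $N_{2r}\le CN_r$.
\begin{proof}
Otherwise, along a scaling sequence, there are monotone solutions whose functions $H_n$ satisfy $|H_n|\le1$ on $B(0,1)$ and $\max_{B(0,2)}|H_n|\to\infty$. Pass to a subsequence along which $\max|H_n|$ has a limit in $[0,\infty]$ on each rational disc. Take the union of the discs where this limit is finite, and let $\Omega$ be its component containing $0$. By the maximum principle, every circle about $0$ of radius at least $3$ leaves $\Omega$. Hence $\partial\Omega$ is infinite.

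Accessible points are dense in $\partial\Omega$. Choose three distinct ones $q_i$, with arcs $\ell_i$ leading to them from $0$ inside $\Omega$. Choose disjoint discs $B_i=B(q_i,s)$ so that $\ell_j$ avoids $\overline{B_i}$ for $j\ne i$. Fix $s'<s$ with $C(s'/s)^\gamma\le\frac14$, and stop $\ell_i$ at a point $p_i\in\Omega\cap B(q_i,s')$. On the stopped arcs we have $|H_n|\le T/4$ for some fixed $T$.

The oscillation of $H_n$ on $B(q_i,s'/8)$ diverges. By \eqref{eq:harnack}, $H_n$ eventually takes values above $T$ and below $-T$ in $B(q_i,s')$. By \eqref{eq:beurling} with $t=-T$, a path in $B_i\cap\{H_n>-T\}$ leads from $p_i$ to $\{H_n>T\}$. Likewise, a path in $B_i\cap\{H_n<T\}$ leads from $p_i$ to $\{H_n<-T\}$. Their initial parts form a connected set $\nu_i\subset B_i\cap\{|H_n|\le T\}$ which contains $p_i$.

Each $\nu_i$ is adjacent to three disjoint connected sets: $\{H_n>T\}$, $\{H_n<-T\}$, and the union of the arcs $\ell_j$, each stopped just before $\nu_j$. This is a $K_{3,3}$ minor in a planar graph, a contradiction.
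\end{proof}

By \eqref{eq:growth}, functions $H_Z$ which are bounded on $B(0,1)$ along a scaling sequence have locally uniform subsequential limits on $\C$. Let $\cL$ be the class of non-constant limits of this kind, together with their negatives. It is closed under non-constant locally uniform limits. Its members satisfy \eqref{eq:beurling}, \eqref{eq:harnack} and \eqref{eq:growth} on all discs. In particular, none of them is constant on a disc or has a local extremum.

\subsubsection*{Step 3} Let $h\in\cL$ and $t<h(z)$. Let $U$ be the component of $z$ in $\{h>t\}\cap B(z,r)$. Then $\sup_U(h-t)\ge C^{-1}\osc_{B(z,r)}h$.
\begin{proof}
Normalise $t=0$, $r=1$ and $\osc_{B(z,1)}h=1$. Put $M(s)=\sup_{U\cap B(z,s)}h$. By Step 2, there is $k$ such that $h$ oscillates by at least $C^{-1}\ell^k$ on each disc of radius $\ell$ in $B(z,1)$. So $U\cap B(z,s)$ contains no disc of radius $CM(s)^{1/k}$. Applying \eqref{eq:beurling} around each point of $U$, and enlarging $C$, we get
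\[
M\big(s-CM(s)^{1/k}\big)\le\tfrac12M(s).
\]
If $M(1)$ were small, we could iterate this indefinitely while keeping $s\ge\frac12$. That would give $h(z)\le0$.
\end{proof}

\subsubsection*{Step 4} There is $L$ such that, for $h\in\cL$, any two points $p,p'$ of $\{h>t\}\cap B(z,r)$ are joined by a path in $\{h>t\}\cap B(z,2Lr)$.
\begin{proof}
Let $t=0$ and $M=\osc_{B(z,r)}h$. We may assume that $h$ vanishes somewhere in $B(z,r)$, so that $|h|\le M$ there. Fix $\varepsilon>0$ with $4\varepsilon<\min(h(p),h(p'))$. Let $H_n\to h$ come from monotone solutions, with $n$ large.

Join $p$ to $p'$ by a path $\ell$ in $\{H_n>3\varepsilon\}$, and close it up by a path $\sigma$ in $B(z,r)$. The connected set $\mathsf N=\{H_n<-2M\}$ avoids this loop. The loop is the boundary modulo $2$ of a set of triangles, which we call \emph{odd}, chosen so that none of them touches $\mathsf N$.

Let $\Gamma$ be a simple cycle approximating $\partial B(z,Lr)$, and let $q\in\Gamma$ have $h(q)\le\varepsilon$. By \eqref{eq:growth}, $\osc_{B(q,Lr/2)}h\ge C^{-1}L^\gamma M$. For large $L$, Step 3 applied to $-h$ therefore joins $q$ to $\{h<-3M\}$ inside $\{h<2\varepsilon\}\cap B(q,Lr/2)$. This path avoids the loop and ends in $\mathsf N$. So no odd triangle touches $q$.

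The boundary of the set of odd triangles inside $\Gamma$ consists, modulo $2$, of $\sigma$, of edges of $\ell$, and of edges of $\Gamma$ on which $h>\varepsilon$. Removing $\sigma$ leaves a chain with boundary $p+p'$, which contains the required path.
\end{proof}

\subsubsection*{Step 5} Suppose that $h_\phi=h_0+h_1\cos\phi+h_2\sin\phi$ belongs to $\cL$ for every $\phi$. Then, for every $r>0$, there is a closed curve $(\phi(s),\ell(s))$ in $(\R/2\pi\mathbb Z)\times B(0,r)$, with $\phi$ of degree one, such that $h_{\phi(s)}(\ell(s))>h_{\phi(s)}(0)$ for all $s$.
\begin{proof}
No $h_\phi$ has a local maximum at $0$. By compactness, we can split the circle into arcs $[\phi_j,\phi_{j+1}]$ and find points $p_j\in B(0,r/2L)$ with $h_\phi(p_j)>h_\phi(0)$ on the $j$-th arc. Keep $\ell=p_j$ while $\phi$ runs through this arc. Then keep $\phi=\phi_{j+1}$ and move from $p_j$ to $p_{j+1}$ using Step 4.
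\end{proof}

\subsubsection*{Step 6} There is a frame satisfying \eqref{eq:adapted}.
\begin{proof}
Write $N=N_r$. We claim that, for all $X,Y$ in the span,
\begin{equation}\label{eq:cs}
\big(\osc_{B(v,r)}H[X,Y]\big)^2\le C\,N(X)N(Y).
\end{equation}
This gives $N(X+Y)\le C(N(X)+N(Y))$. So $\sqrt N$ is a quasi-norm on a two-dimensional space, and it is comparable to a Euclidean norm by John's theorem. An orthonormal basis then satisfies \eqref{eq:adapted}.

Suppose \eqref{eq:cs} fails along a scaling sequence. Choose $(X,Y)$ to maximise the ratio of its two sides. Normalise $w,y,u$ to vanish at a vertex nearest $0$, with $\osc w=\osc y=1$ on $B(0,1)$. Then $N(Y)\to0$, so $u\to0$ locally uniformly. As $H_{X+sY}=w+2sy+s^2u$, we may assume that $w$ and $y$ converge; we keep their names for the limits.

Comparing $(X,Y)$ with the pair $(X+sY,Y)$ gives $\osc_{B(0,1)}(w+2sy)\ge1$. Thus $w+2sy\in\cL$ for all $s$. Letting $s\to\infty$ gives $y\in\cL$. In the limit $x=w/2$, so Step 5 applies to $h_\phi=x\cos\phi+y\sin\phi$.

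The resulting curve $\cS\circ\ell$ has positive inner product with $e^{i\phi}$, so it winds once around all points near the origin. The same holds before the limit. Hence the images of $B(0,1)$ cover a fixed disc about the origin of the $\cS$-plane. On that disc, the quads shrink and $\cQ-x=u\to0$.

After a dilation, Proposition \ref{prop:crease} applies. It shows that, on a fixed disc $B(0,8s)$ of the drawing, $w+t|y|$ is a uniform limit of functions $H_{\tilde X}$ with $\tilde X$ regular, for every $t>0$. Applying \eqref{eq:harnack} to their negatives, we get
\[
\osc_{B(0,s)}(w+t|y|)\le C\sup_{B(0,8s)}|w| .
\]
Letting $t\to\infty$ shows that $y\equiv0$ on $B(0,s)$. This contradicts $y\in\cL$.
\end{proof}

\subsubsection*{Step 7} The frame of Step 6 satisfies \eqref{eq:separate}.
\begin{proof}
The upper bound follows from Step 2. Suppose the lower bound fails along a scaling sequence, with $v\to0$, $v''\to q$ and $|q|=1$. We may assume that $(\cS,\cQ)$ converges locally uniformly. By \eqref{eq:rotate} and \eqref{eq:adapted}, the limits $h_\phi=\cQ+x\cos\phi+y\sin\phi$ all belong to $\cL$. In the limit $d(0,q)=0$, so the differences $h_\phi(0)-h_\phi(q)$ all have one sign. Exchanging the two points if necessary, we may assume they are non-negative.

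Take the curve of Step 5 in $B(0,\frac12)$. For large $n$, the increments of the embedding from $v''$ to $\ell(s)$ satisfy
\[
\Delta\cQ+\operatorname{Re}\big(e^{-i\phi(s)}\Delta\cS\big)>0,\qquad|\Delta\cQ|\le|\Delta\cS|,
\]
the second inequality being achronality. Hence $e^{-i\phi(s)}\Delta\cS$ avoids $(-\infty,0]$, and $\cS\circ\ell$ winds once around $\cS(v'')$. So $\cS(v'')$ lies in the image of $B(0,\frac12)$, which contradicts the injectivity of $\cS$.
\end{proof}

This finishes the proof of Proposition \ref{prop:distortion}, and with it that of Theorem \ref{thm:main}.

\end{document}
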